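# Simplicial volume of one-relator groups and the halting problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heuer and Löh introduced a simplicial volume $\|G_r\|$ for one-relator groups. They asked when the formula $\|G_r\|=4\cdot\operatorname{scl}(r)-2$ holds, whether $\|G_r\|$ can be irrational, and whether it is computable. From every Turing machine we construct a two-generator small cancellation relator $r$ such that the formula holds if the machine runs forever, while $\|G_r\|$ is transcendental if it halts. Hence the formula is undecidable and $\|G_r\|$ cannot be computed exactly. The proof expresses the least density of defects in a tiling problem on hyperbolic surfaces through the simplicial volume of a one-relator group.

## 1 Introduction

Let $r$ be a non-trivial element of the commutator subgroup $F(S)'$ of a free group and let $G_r=\langle S\mid r\rangle$. Then $H_2(G_r;\mathbb Z)$ is infinite cyclic, and the *simplicial volume* $\|G_r\|$ is the $l^1$-semi-norm of a generator [HL22]. The *stable commutator length* of the relator is $\operatorname{scl}_S(r)=\lim_k \operatorname{cl}_S(r^k)/k$. Both invariants minimise the complexity of surfaces, which are closed in the first case and bound powers of $r$ in the second. The example of surface groups led Heuer and Löh to their main question.

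**Question 1.1** ([HL22, Question 1.2]). For which $r$ do we have $\|G_r\|=4\cdot\operatorname{scl}_S(r)-2$?

They proved the formula for decomposable relators, proved it approximately for high powers and small cancellation relators, and found a counterexample. Semidetnov [Sem26] showed that $\operatorname{scl}_S(r)$ is not determined by $G_r$. Stable commutator length in free groups is rational and computable by linear programming [Cal09b], as are Wilton's curvature invariants of 2-complexes [Wil22]. Heuer and Löh left open whether $\|G_r\|$ is rational and whether it is computable [HL22, Section 1].

All three problems are addressed by one construction. Let $F_2$ be the free group of rank 2.

**Theorem A** (halting dichotomy; Section 6). *There is an algorithm that, given a Turing machine $T$ and an integer $k\ge 6$, produces a relator $r\in F_2'$ satisfying $C'(1/k)$ such that:*

1. *If $T$ does not halt, then $\|G_r\|=4\cdot\operatorname{scl}(r)-2$, and this number is an integer.*
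2. *If $T$ halts, then $\|G_r\|$ is transcendental.*

These groups are torsion-free and hyperbolic.

### Undecidability

**Corollary B.** *Let $k\geq 6$ and consider the relators $r\in F_2'$ that satisfy $C'(1/k)$.*

1. *Those with $\|G_r\|=4\cdot\operatorname{scl}(r)-2$ do not form a recursively enumerable set.*
2. *No algorithm decides whether $\|G_r\|$ equals a given integer, whether it is rational, or whether it is algebraic.*

Thus Question 1.1 has no answer in terms of finitely checkable certificates, and Calegari's algorithm has no analogue for $\|G_r\|$.

### Irrational simplicial volumes

**Theorem C** (irrational values; Section 6). *For every $k\ge6$ there are $C'(1/k)$ relators $r,r'\in F_2'$ such that $\|G_r\|$ is transcendental and $\|G_{r'}\|$ is a quadratic irrational. In particular, no closed surface is extremal for the fundamental class of $G_r$ or of $G_{r'}$.*

Transcendental values were known for stable commutator length in finitely presented groups [Zhu08] and for simplicial volume of 4-manifolds [HL24]. Those examples come from groups acting on the circle, and we do not use them.

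### Simplicial volume via tilings

A surface computing $\operatorname{scl}(r)$ may wind around $r$ many times, whereas the disks of a van Kampen diagram close up after one turn. Computing $\|G_r\|$ is therefore a two-dimensional tiling problem. We show that one relator can impose an arbitrary local rule on such tilings, and that $\|G_r\|$ then measures the least density of violations (Theorem 3.4). Next we design a rule whose best tilings consist of horoballs in which the $k$-th horocycle performs the $k$-th step of a computation (Theorem 4.2).

Computation in hyperbolic tilings goes back to Robinson [Rob78]; see also [Kar07, Mar08]. Describing a tessellation by rows and a substitution is an idea used for surface groups in [CGS17, ABM19]. Quadratic irrationals occur as isoperimetric constants of regular tessellations [HJL02]. Our setting needs two further things: the rule must have a description much shorter than the perimeter of a tile, and the errors caused by defects must be bounded linearly. The passage to two generators adapts the argument behind the random isometry theorem of Calegari and Walker [CW11].

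### Follow-up questions

Our relators are very long, and their simplicial volumes are large and can be approximated to any precision. We therefore do not settle the following.

**Question 1.2.**

1. Is there an algorithm that approximates $\|G_r\|$ for arbitrary $r$?
2. Is there a gap above $0$ [HL22, Question 1.3]?

### Organisation of this article

Section 2 recalls van Kampen diagrams. Section 3 turns local rules into relators, and Section 4 turns machines into local rules. Section 5 reduces the number of generators. The main results are proved in Section 6.

## 2 Preliminaries

### 2.1 Pairings and van Kampen diagrams

Write cyclically reduced words $w_1,\dots,w_k$ around oriented disks. A *pairing* partitions their letters into pairs of mutually inverse letters. Gluing accordingly gives a closed oriented surface $\Sigma$, possibly disconnected. Its *genus* is the sum of the genera of its components, and $\chi^-(\Sigma)$ is the Euler characteristic of the union of its non-spherical components.

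If every $w_j$ is $r$ or $r^{-1}$, the pairing is a *van Kampen diagram*. Its *degree* $D$ is the number of positive disks minus the number of negative disks. We write $\operatorname{cl}_S(w_1+\dots+w_k)$ for the least commutator length of a product of conjugates of the $w_j$.

**Proposition 2.1** (known descriptions). *Let $r\in F(S)'\setminus\{e\}$ be cyclically reduced.*

1. *If $w_1\cdots w_k\in F(S)'$, then $\operatorname{cl}_S(w_1+\dots+w_k)$ is the least genus of a pairing* [Cul81].
2. *$\|G_r\|$ is the infimum of $-2\chi^-(\Sigma)/D$ over van Kampen diagrams with $D>0$* [HL22, Proposition 4.2].
3. *$\|G_r\|$ is the infimum of $4\,(\operatorname{cl}_S(r^{\epsilon_1}+\dots+r^{\epsilon_k})-1)/|\sum\epsilon_j|$ over signs $\epsilon_j=\pm1$ with non-zero sum* [HL22, Corollary 3.13].
4. *Suppose that the $w_j$ are positive powers of $r$ with total exponent $D$, and that no component of $\Sigma$ is a sphere. Then $\|G_r\|\le-2\chi(\Sigma)/D$ and $\operatorname{scl}_S(r)\le(k-\chi(\Sigma))/2D$* [HL22, Proposition 3.11; Cal09a, Proposition 2.10].

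**Lemma 2.2** (zipping). *Let $x,x'$ be paired letters. Let $y$ follow $x$ and let $y'$ precede $x'$, or vice versa. Suppose that $y,y'$ are mutually inverse but are paired with other letters $z,z'$. Pairing $y$ with $y'$ and $z$ with $z'$ instead increases neither the genus nor $-\chi^-$.*

*Proof.* At one end of the two affected edges a vertex splits in two. At the other end, either two vertices merge or one splits. In the first case the component stays connected and keeps its Euler characteristic. In the second case its Euler characteristic grows by 2 and it falls into at most two components. ∎

A *piece* of $r$ is a word that occurs in two different positions in the cyclic words $r^{\pm1}$. The condition $C'(1/k)$ says that all pieces are shorter than $|r|/k$.

A van Kampen diagram is *reduced* if no letter of a positive disk is paired with the corresponding letter of a negative disk. Two such disks can be zipped into a sphere and discarded, so reduced diagrams suffice in Proposition 2.1(2). In a reduced diagram, a path whose interior vertices have degree 2 spells a piece.

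### 2.2 Labellings on finite covers

We will label corners or edges of a surface by elements of a finite set, subject to bijections that transport labels between neighbours. If transport around each elementary loop is trivial, it defines an action of the fundamental group, and a consistent labelling exists on a finite cover. For labels on corners, the elementary loops go around vertices, edges and faces. For labels on edges, transported across corners, they go around vertices and faces.

## 3 From local rules to relators

In this section we encode a local rule in a single relator. Throughout the article, $q:=127$.

### 3.1 Setup and notation

**Definition 3.1** (local rule). A *local rule* consists of:

- a non-empty finite set of *states*, each with $q$ *slots* indexed by $\mathbb Z/q$;
- a division of the slots into *active* and *idle* ones;
- a symmetric relation on the active slots, called *fitting*.

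The rule has *size* $s\ge2$ if states are encoded by at most $s$ bits and these data are given by Boolean circuits with at most $s$ gates.

**Definition 3.2** (patch, defect density). Take finitely many vertices, give each a state, and join some disjoint pairs of fitting slots by edges. An unused active slot is a *defect*.

The *corner* $(v,i)$ lies between the slots $i$ and $i+1$ of $v$. If slot $i+1$ of $v$ is joined to slot $j$ of $v'$, then $(v',j)$ is the successor of $(v,i)$. The corners fall into cycles, the *closed faces*, and maximal chains, the *open faces*. We speak of an *$L$-patch* if every closed face has exactly $L$ corners and every open face has at most $L$.

Let $V(P)$ and $\delta(P)$ be the numbers of vertices and defects of $P$. The *defect density* of the rule is
$$h:=\inf\{\delta(P)/V(P)\mid P\text{ a non-empty }L\text{-patch}\}.$$

A sequence of $L$-patches is *tame* if, after a univalent vertex is attached to each defect, all but $o(V)$ corners lie in closed faces with $L$ corners or in open faces with at most three corners.

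**Setup 3.3.** We are given a local rule of size $s$ and an integer $M\ge s^C$, where $C$ is a sufficiently large absolute constant. We put $n:=M!$ and $L:=2qn$.

**Theorem 3.4** (realisation of local rules). *In the situation of Setup 3.3, one can compute a set $S$ and a cyclically reduced word $r\in F(S)'$ such that:*

1. *We have $|r|=L$ and $|S|\le L/M$, and all pieces of $r$ have length at most $2q$.*
2. *If $\delta/V$ converges to $h$ along some tame sequence, then*
$$\|G_r\|=2n(q-2)-2+\frac{2nh}{q+h}.$$
*If in addition $h=0$, then $\|G_r\|=4\cdot\operatorname{scl}_S(r)-2$.*

### 3.2 From local rules to additive equations

Consider a black or white vertex with edges indexed by $\mathbb Z/q$. A *tagging* gives each edge two *tags*, one for its black end and one for its white end. A tag is either the *joker* or a triple consisting of a state, a slot and a sign. The tagging is *valid* if there are $\omega,j,\rho$ such that, for all $i$:

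- the vertex's own tag on edge $i$ is $(\omega,j+\rho i,\rho)$;
- if this slot is active, then the opposite tag is the joker, or it has sign $\rho$ and names a fitting slot.

There is a circuit with $O(s)$ gates whose output is $0$ exactly for valid taggings. We use the same wiring for both colours, with one constant gate recording the colour. Its *variables* are the input bits, each belonging to an edge, and the outputs of the gates. We arrange that each gate involves three distinct variables and that each variable is involved in one, two or three gates.

**Moduli.** Assign the first $O(s)$ primes to the variables, giving the prime 2 to the final output $o$. Let $m_z$ be the largest power of the prime of $z$ that divides $n$. Put
$$m:=\prod_z m_z,\qquad N:=n/m.$$
Then $N$ is coprime to $6m$. Mertens' estimate gives $\log m=O(M\log s)$, while $\log n\ge M(\log M-1)$. So for large $C$ we have
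$$N>2m^q+2qm^2.\tag{1}$$

Let $\epsilon_i$ be $1$ for $i=0$ and $0$ otherwise. We encode a value $x\in\{0,1\}$ of $z$ by $x\in\mathbb Z/m_z$, with two exceptions. The output $o$ is encoded by $x\cdot m_o/2$. At white vertices, an input on edge $i$ is encoded by $\epsilon_i-x$. A gate $\Gamma$ thus determines a set $U_\Gamma\subset\prod_{z\in\Gamma}\mathbb Z/m_z$ of four admissible triples.

**Indices.** Give each variable two *terminals* $(\alpha_z,\beta_z)$, namely $(i-1,i)$ for an input on edge $i$ and $(0,2)$ for all other variables. Give each gate five indices $j_0,\dots,j_4\in\mathbb Z/q$. Let $J_z$ consist of the terminals of $z$ and the indices of its gates.

We require that the members of each $J_z$ are distinct, and non-adjacent except for the two terminals of an input. A greedy choice achieves this: each new index must avoid at most $6+30+4=40$ indices and their neighbours, and $120<q$.

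**Equations.** For $p\in\mathbb Z/m$, let $[p]_z$ and $[p]_\Gamma$ be the corresponding basis elements of the free abelian groups on $\mathbb Z/m_z$ and on $\prod_{z\in\Gamma}\mathbb Z/m_z$. For *phases* $(p_i)_{i\in\mathbb Z/q}$ in $\mathbb Z/m$, consider the equations

$$\sum_{a=1}^4[p_{j_a}]_\Gamma=\sum_{y\in U_\Gamma}[p_{j_0}+y]_\Gamma\quad\text{for each gate }\Gamma,\tag{E1}$$
$$[p_{j_0}]_z=[p_{\alpha_z}]_z,\quad[p_{j_1}]_z=[p_{\beta_z}]_z\quad\text{for each }\Gamma\text{ and }z\in\Gamma,\tag{E2}$$
$$[p_2]_o=[p_0]_o.\tag{E3}$$

They are invariant under a common translation of the phases, and they involve $p_i\bmod m_z$ only for $i\in J_z$. For each colour $\nu$ they combine into a single equation $\sum_iF_i^\nu(p_i)=0$ in a free abelian group $\Lambda$ of finite rank.

The vectors $\sum_iF_i^\nu(p_i)$ and $F_i^\nu(p)-F^\nu_i(p')$ have coordinates in $[-4,4]$. As $N$ is coprime to 6, a random homomorphism $\Lambda\to\mathbb Z/N$ kills a given non-zero one of them with probability $1/N$. By (1), some homomorphism $\varphi$ kills none, and we can find it by search. Put $f_i^\nu:=\varphi\circ F_i^\nu$.

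**Lemma 3.5.**

1. *If $\sum_if_i^\nu(p_i)=0$, then the jumps $p_i-p_{i-1}$, read modulo $m_z$ for the inputs $z$ on edge $i$, encode a valid tagging.*
2. *For every tagging there is a solution of (E1) and (E2) in which, modulo $m_z$, the phase $p_{\alpha_z}$ is $0$ and $p_{\beta_z}$ encodes the value of $z$. It solves (E3) if and only if the tagging is valid.*
3. *If $p\not\equiv p'\bmod m_z$, then $f^\nu_{\alpha_z}(p)\ne f^\nu_{\alpha_z}(p')$.*

*Proof.* In the first part, all equations hold by the choice of $\varphi$. By (E1), $p_{j_1}-p_{j_0}$ reduces to an element of $U_\Gamma$. By (E2), its $z$-component is $p_{\beta_z}-p_{\alpha_z}$. These differences therefore encode a computation of the circuit, and its output is $0$ by (E3).

For the second part, work modulo the $m_z$ with $z\in\Gamma$. Let $p_{j_0}$ be $0$, let $p_{j_1}$ be the triple that occurs at $\Gamma$, and let $p_{j_2},p_{j_3},p_{j_4}$ be the other three triples. No conflicts arise, because the members of $J_z$ are distinct.

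The third part follows from (E2) and the choice of $\varphi$. ∎

### 3.3 The relator

A *position* $t\in\mathbb Z$ has *index* $i=t\bmod q$, *colour* $\nu$ (black for even $t$, white for odd $t$) and *phase* $p(t)=\lfloor t/2q\rfloor\bmod m$. Write $f(t):=f^\nu_i(p(t))$. For a parameter $w\in\mathbb Z/N$, define $u_t\in\mathbb Z/N$ by $u_0=0$ and
$$u_{t+1}=\begin{cases}-u_t-f(t)&t\equiv0\pmod{2q},\\ u_t+f(t)+w&t\equiv1\pmod{2q},\\ -u_t+f(t)&t\equiv q+1\pmod{2q},\\ u_t+f(t)-w&t\equiv q+2\pmod{2q},\\ u_t+f(t)&\text{otherwise.}\end{cases}\tag{2}$$

The signs and shifts are chosen for two purposes.

- Composing the maps of one colour $\nu$ in the order of their indices $0,\dots,q-1$, with arbitrary phases $p_i$, gives the translation by $\sum_if_i^\nu(p_i)$.
- Composing the maps for $t=0,\dots,2qm-1$ gives the translation by $-2mw+c$, where $c$ does not depend on $w$.

Since $2m$ is a unit modulo $N$, we can choose $w$ with $-2mw+c=1$. Then $t\mapsto(t\bmod 2qm,\,u_t)$ is a bijection $\mathbb Z/L\to\mathbb Z/2qm\times\mathbb Z/N$. We set
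$$S:=\{x_{i,u}\mid i\in\mathbb Z/q,\ u\in\mathbb Z/N\},\qquad r:=\prod_{t=0}^{L-1}x_{t\bmod q,\;u_t}^{(-1)^t}.$$
The corner between the letters $t$ and $t+1$ receives the index, colour and phase of $t$.

*Proof of Theorem 3.4(1).* The word $r$ is cyclically reduced. Every generator occurs $m$ times with each sign, so $r\in F(S)'$. Also $|S|=L/2m\le L/M$.

Indices increase along $r$ and decrease along $r^{-1}$, so these two words have no common subword of length 2. Suppose that a word of length $2q+1$ starts at two different positions of $r$. These positions agree modulo $2q$ and have the same value of $u$. Hence their phases differ modulo some $m_z$, and the difference persists along the word. At a corner of index $\alpha_z$, Lemma 3.5(3) shows that the next letters differ, a contradiction. ∎

The signs in $r$ alternate. So every vertex of a pairing is a sink or a source, and all its corners have the same colour.

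Consider an edge of index $i$ between two positive disks. It pairs an even letter $t$ with an odd letter $t'$. The jump of the phase across it is $p(t)-p(t'-1)$ at its black end and $p(t')-p(t-1)$ at its white end. Thus
$$\text{jump at the black end}+\text{jump at the white end}=\epsilon_i.\tag{3}$$

### 3.4 The lower bound

**Proposition 3.6.** *In the situation of Setup 3.3, we have*
$$\|G_r\|\ge2n(q-2)-2+\frac{2nh}{q+h}\quad\text{and}\quad4\cdot\operatorname{scl}_S(r)\ge2n(q-2).$$

*Proof.* Take a reduced van Kampen diagram of degree $D>0$ with $D_-$ negative disks. Around a vertex, the edge index rises by one at positive corners and falls by one at negative corners. So a vertex $v$ with $b_v$ negative corners has $b_v+qk_v$ positive corners, for some $k_v\in\mathbb Z$. We have $\sum k_v=2nD$, and counting cells gives
$$-\chi(\Sigma)=\bigl(n(q-2)-1\bigr)D+\sum_v(k_v+b_v-1)-2D_-.\tag{4}$$

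Call $v$ *good* if $(k_v,b_v)=(1,0)$. The case $(k_v,b_v)=(0,1)$ is that of degree 2. Both kinds contribute $0$ to the sum. All other vertices are called *bad*. They satisfy $k_v+b_v\ge2$, because $b_v\ge q|k_v|$ when $k_v<0$.

By the bound on pieces, each negative disk has at least $n$ corners at bad vertices. Let $B$ be the sum of the degrees of the bad vertices. Since $1-2/n-1/q\geq1/2$, we obtain
$$\sum_v(k_v+b_v-1)-2D_-\ \ge\ \sum_{v\text{ bad}}\Bigl(k_v+b_v-1-\frac{2b_v}n\Bigr)\ \ge\ \sum_{v\text{ bad}}\Bigl(\frac{k_v}2+\frac{b_v}q\Bigr)=\frac B{2q}.\tag{5}$$

The value of $u$ closes up around a good vertex, so its phases satisfy $\sum_if^\nu_i(p_i)=0$. By Lemma 3.5(1), it has a valid tagging and hence a state. By (3), two good vertices read the same tags on a common edge.

The good vertices, together with the edges joining their active slots, therefore form an $L$-patch $P$. Indeed, the sign $\rho$ is constant on components, so each face of $P$ runs in one direction along the boundary of a positive disk. Every defect of $P$ leads to a bad vertex, so $hV(P)\le B$. Moreover, $2nD=\sum k_v\le V(P)+B/q$. Together these give
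$$\frac B{2q}\ge\frac{nDh}{q+h}.$$
Now (4), (5) and Proposition 2.1(2) prove the first inequality.

In a pairing of the single word $r^k$, every vertex has degree at least $q$. So $2\operatorname{cl}_S(r^k)-2\ge kL(1/2-1/q)-1$, which gives the second inequality. ∎

### 3.5 The upper bound

*Proof of Theorem 3.4(2).* Let $P$ be a member of the tame sequence, with $V$ vertices and $\delta$ defects. We turn $P$ into a pairing of positive powers of $r$, passing to finite covers as needed.

*Step 1: a closed surface.* Attach a univalent vertex to each defect. Take a mirror copy of the result, with all cyclic orders reversed, and join every idle slot to its mirror image. Fill the faces with disks. The resulting surface has $Z=2(qV+\delta)$ corners.

An open face with $l$ corners has become a face of length $2l$. By tameness, the number $Z'$ of corners in faces whose length does not divide $L$ is $o(V)$.

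Make each univalent vertex a cone point of order $2q$. In each face of length $l$ put a cone point of order $L/\gcd(l,L)$. Each corner contributes at most $1/q+1/L-1/2<0$ to the orbifold Euler characteristic. Hence the orbifold is finitely covered by a surface $\Sigma$ without spherical components. Its vertices have degree $q$ or $2q$, and its face lengths are multiples of $L$.

*Step 2: indices, colours and tags.* Label the corners by $t\bmod2q$, so that the label rises by $1$ along faces and by $q+1$ around vertices. Transport around vertices, edges and faces is trivial, so this is possible on a finite cover. Corners and edges now have indices, and vertices have colours.

Tag each end of an edge at a vertex of degree $q$ with its state and slot. Use the sign $+1$ over $P$ and the sign $-1$ over the mirror copy. These taggings are valid. At vertices of degree $2q$ use jokers. The corners of such a vertex form two rounds of indices $0,\dots,q-1$, each with an invalid tagging.

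For every vertex and round, prescribe the phases modulo $m_z$ at the indices in $J_z$ by Lemma 3.5(2). In second rounds, add $m_o/2$ to all prescribed phases modulo $m_o$. The errors in (E3) of the two rounds are then $[m_o/2]_o-[0]_o$ and its negative. Hence the sum of all $F^\nu_i(p_i)$ around each vertex is zero.

*Step 3: jumps.* We choose jumps across the edges that satisfy (3) and realise the differences of the prescribed phases. It suffices to do this modulo each $m_z$. Let $a(e)$ denote the jump at the black end of $e$.

The set $J_z$ cuts the edges around each vertex into runs, and the sum of the jumps along each run is prescribed. A run consisting of one edge occurs only for an input $z$. There we take $a(e)$ to be the value of $z$, which is correct at both ends.

In every other run of indices, select two consecutive indices $i,i+1$ and put $a(e)=0$ for the remaining ones. The conditions then prescribe $a(e)+a(e')$ at each corner of index $i$, where $e,e'$ are its two edges. These edges and corners form cycles of even length. On such a cycle the system is solvable if the alternating sum of the prescribed values vanishes.

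Counting the edges of index $i$, oriented from white to black, defines an integral cocycle that is non-zero on the cycle. So in the mod $d$ homology cover, for sufficiently divisible $d$, all these cycles lift with degrees divisible by $m$. There all alternating sums vanish, and the jumps exist.

*Step 4: phases and letters.* Transport phases around vertices by the jumps, and along faces as in $r$. Transport is trivial around vertices by Step 3, around edges by (3), and around faces because $m$ divides $n$. So on a finite cover every corner has a phase, and hence a position modulo $2qm$.

At each vertex the phases agree with the prescribed ones up to a translation. Therefore the $f^\nu_i(p_i)$ sum to zero around each vertex.

Finally, transport values $u\in\mathbb Z/N$ on the edges across corners by (2). Transport around vertices is trivial, as just seen. It is trivial around faces because their lengths are multiples of $L$. On a further cover every edge thus carries a generator, and every face spells a positive power of $r$.

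*Step 5: counting.* We may take the same number of sheets over all components. Per sheet, $\Sigma$ has $Z/2$ edges, $(Z-\delta)/q$ vertices and at least $(Z-Z')/L$ faces, and the total exponent is $Z/L$. Proposition 2.1(4) gives
$$\|G_r\|\le2n(q-2)-2+\frac{2n\delta}{qV+\delta}+\frac{2Z'}Z,\qquad4\cdot\operatorname{scl}_S(r)\le2n(q-2)+\frac{2n\delta}{qV+\delta}.$$
Passing to the limit and using Proposition 3.6 completes the proof. ∎

## 4 From machines to local rules

We now construct a rule whose defect density records the run of a machine.

**Setup 4.1.** A *machine* has a finite set of *moves* and a relation specifying which move may follow which. On each of two stacks, a move pushes a given symbol, pops a given symbol, or does nothing. The initial move $\sigma_0$ does nothing and follows no move.

A *run* is a sequence of moves that starts with $\sigma_0$ and empty stacks, respects the relation, and in which each pop finds its symbol on top of the stack. We assume that there is exactly one run $\sigma_0,\dots,\sigma_k$ for each $k$. Some moves are *marked*, and $E:=\{k\mid\sigma_k\text{ is marked}\}$.

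For $M\ge q$ and $L=2q\cdot M!$, define $\lambda>1$, $\eta$ and $\theta$ by
$$\lambda+\lambda^{-1}=(q-2)(L-2)-2,\qquad\eta:=\frac{q-2}{\lambda+1},\qquad\theta:=(1-\lambda^{-1})\sum_{k\in E}\lambda^{-k}.$$

A deterministic Turing machine that runs forever can be put in this form by keeping the two halves of its tape on the stacks. Note that $\lambda$ is a quadratic irrational and an algebraic unit.

**Theorem 4.2** (defect density of a machine). *There is an absolute constant $K\in\mathbb N$ with the following property. In the situation of Setup 4.1, one can compute a local rule of size $O((\log M)^2)$, with implied constant depending on the machine, whose defect density is*
$$h=\frac{\theta}{L^K(2-\eta+\theta)-\theta}.$$
*This value is the limit of $\delta/V$ along a tame sequence.*

### 4.1 The rule

There are *row vertices* and *adders*. A row vertex has a move and a *type* $t\in\{0,1\}$. Its slots, in cyclic order, are
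$$\text{left},\quad\text{up (only if }t=1),\quad\text{right},\quad\text{down}_d,\dots,\text{down}_1,\qquad\text{where }d=q-2-t.$$
It is a *floor vertex* if its move is $\sigma_0$. All slots of row vertices are active, apart from some down slots of floor vertices.

The *inner corners* are all corners of non-floor row vertices, together with the $1+t$ corners of a floor vertex that lie between its left and right slots. The signals described below are part of the state, and fitting slots must carry equal signals.

**Rows.** A right slot fits only left slots of vertices with the same move. Each row vertex carries a residue modulo a fixed prime $\ell\in(M,2M]$, which increases by one to the right. A *row* is a maximal path or cycle of such horizontal edges. Down slots of non-floor vertices fit only up slots, and the upper move must be allowed to follow the lower move.

**Brackets.** The following applies to each stack separately. A vertex whose move pops $\gamma$ emits an opening bracket $[_\gamma$ through $\text{down}_2$ and a closing bracket $]$ through $\text{down}_3$. A bracket arriving through the up slot leaves through $\text{down}_1$ unless it is cancelled. No other brackets leave a vertex, and none may arrive at a floor vertex.

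Cancellation occurs only in rows whose move pushes a symbol $\gamma$. There, whenever two consecutive arriving brackets are an opening and a closing one, in this order, they cancel, and the opening one must be $[_\gamma$. To make this condition local, every horizontal edge records the kinds of the nearest arriving brackets on its two sides. A vertex without a bracket copies the record, and a vertex with a bracket checks the entries that refer to it.

**Reports.** The *report* of a row vertex is its type and its move. A non-floor vertex sends its own report through $\text{down}_4$. It passes a report arriving through its up slot on to $\text{down}_1$, and sends no others. A floor vertex *holds* its own report and the arriving one, if there is one.

**Tokens.** Let $c_0,c_1,\dots$ be the periodic sequence with period $(2q,2,3,\dots,M)$. The product over one period is $L$. A *token* has a value $a\cdot c_0\cdots c_{j-1}$ with $1\le a<c_j$, stored as $(j,a)$. There are *area* tokens of value at most $L$ and *cost* tokens of value at most $L^K$.

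An adder has two input slots and one output slot. Its inputs are tokens $(j,a),(j,a')$ of the same kind and of less than maximal value, with $a+a'\le c_j$. Its output is their sum. For each report that it holds, a floor vertex has the following among its down slots:

- an area output whose value ($1$, $2$ or $q$) is the number of inner corners of the reporting vertex;
- a *demand* slot, if the reported type is 1;
- a cost output of value 1, if the reported move is marked.

Outputs fit inputs carrying the same token, and area outputs of value $L$ fit demand slots. A cost output of value $L^K$ fits nothing. Each input, output and demand slot lies between two idle slots. All remaining slots of adders and down slots of floor vertices are idle.

States have $O(\log M)$ bits, and the conditions involve only additions, comparisons and a fixed table. So the rule has the stated size.

### 4.2 The structure of patches

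Fix an $L$-patch. Let $X$ be the number of row vertices, $Y$ the number of those of type 1, and $R$ the number of those with a marked move. Let $I$ be the number of inner corners. Let $\delta_1$ count the defects at cost outputs and $\delta_0$ all other defects.

We write $O^*(x)$ for a quantity of absolute value at most $L^cx$, where $c$ is an absolute constant that does not depend on $K$.

**Lemma 4.3** (bookkeeping). *We have*
$$I=LY+O^*(\delta_0),\qquad R\le L^K\delta_1+O^*(\delta_0),\qquad V=2X-Y+R-\delta_1+O^*(\delta_0).$$

*Proof.* Reports travel along edge-disjoint paths, and each defect loses or creates at most one. So, up to errors $O(\delta_0)$, the floor emits $X$ area tokens of total value $I$ and $R$ cost tokens, and it has $Y$ demand slots.

Adders preserve value, which gives the first two statements. Each adder has one more input than output, so there are $X-Y+R-\delta_1+O(\delta_0)$ adders. This gives the third statement. ∎

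Successors of inner corners are inner. A face of inner corners moves as follows. After descending along a vertical edge, it runs to the right up to the next vertex of type 1 and ascends. It then takes at most one step to the left and descends again.

A closed inner face without a descent would be a cyclic row of length $L$. This is impossible, since $\ell\nmid L$. A *cell* is a closed inner face with exactly one descent.

A non-floor row vertex $v$ is *regular* if each of its down slots is the descent of a cell, and *irregular* otherwise. Let $v$ be regular. The bottoms of its first $d-1$ cells have $L-2$ edges, and the bottom of the last one has $L-3$ edges. The left endpoints of these edges are the *children* of $v$. They form a horizontal path with
$$d(L-2)-1\text{ vertices, of which }d\text{ have type }1.\tag{6}$$
The right neighbour $v^+$ of $v$ exists, and the last child of $v$ is followed by the lower end of the slot $\text{down}_1$ of $v^+$. A row vertex is a child at most once, because the corner before its right slot lies in only one face. If it is not a child, we call it an *orphan*.

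**Lemma 4.4.** *There are $O^*(\delta_0)$ irregular vertices and orphans.*

*Proof.* Open inner faces end at defects, so together they have at most $L\delta_0$ corners. Suppose that there are $A$ closed inner faces, of which $A'$ are not cells. Then $I\le LA+L\delta_0$. Different descents end at different vertices of type 1, so $Y\ge A+A'$. Lemma 4.3 gives $A'=O^*(\delta_0)$.

Thus only $O^*(\delta_0)$ inner corners lie outside cells. Every irregular vertex has such a corner. Every orphan has such a corner or lies on a cell of an irregular vertex. ∎

**Lemma 4.5** (rows compute). *Suppose that the descendants of $v$ in generations $0,\dots,k-1$ are regular and that those in generation $k$ are floor vertices. Then the move of $v$ is $\sigma_k$.*

*Proof.* Each generation is a horizontal path and so has a single move. By induction, the moves below $v$ are $\sigma_{k-1},\dots,\sigma_0$. The move of $v$ may follow $\sigma_{k-1}$. It remains to check that, if it pops $\gamma$ from a stack, then $\gamma$ is on top of that stack.

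Follow the two brackets emitted by $v$ downwards, and consider the word formed by them and the brackets between them. Initially it is $[\,]$. A popping row inserts at least one factor $[\,]$ into every gap of this word. Afterwards the inserted factors are the only factors $[\,]$. A pushing row deletes all factors $[\,]$, and so it undoes the most recent insertion that is still present.

Therefore the word is again $[\,]$ when it reaches the first push that is not matched by an intermediate pop. Such a push exists, since otherwise the brackets would arrive at the floor. It supplies the top symbol of the stack at time $k-1$, and the cancellation rule forces this symbol to be $\gamma$. ∎

### 4.3 Frequencies via towers

The following estimate is the reason why defects cannot lower the density.

**Proposition 4.6.** *We have $Y=\eta X+O^*(\delta_0)$ and $R=\theta X+O^*(\delta_0)$.*

*Proof.* For a row vertex $v$ of type $t$, put
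$$\mu'(v):=t-\eta,\qquad\mu(v):=1-\frac{\mu'(v)}{(\lambda-1)\eta}\in(\tfrac12,2).$$
If $v$ is regular, then by (6) the sums of $\mu$ and $\mu'$ over its children are $\lambda\mu(v)$ and $\lambda^{-1}\mu'(v)$, respectively.

**Claim 4.7.** *The sum of $\mu'$ over any union of rows is $O^*(\delta_0)$.*

*Proof.* Put $\psi(u):=0$ for orphans. For a child $u$ of $v$, let $\psi(u)$ be $\lambda^{-1}\psi(v)$ plus the sum of $\mu'$ over the children of $v$ that precede $u$. This system is a contraction, so it has a unique solution, and $|\psi|\le2qL$.

Let $\Delta(u):=\psi(u)+\mu'(u)-\psi(u^+)$, omitting the last term if $u^+$ does not exist. If $u$ is a child other than a last child, then $\Delta(u)=0$. If $u$ is the last child of $v$ and $v^+$ is regular, then $\Delta(u)=\lambda^{-1}\Delta(v)$. By Lemma 4.4, only $O^*(\delta_0)$ other vertices remain. Hence
$$\sum|\Delta|\le\lambda^{-1}\sum|\Delta|+O^*(\delta_0),$$
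and so $\sum|\Delta|=O^*(\delta_0)$. Along each row the $\psi$-terms telescope, and at most $\delta_0$ rows are not cycles. ∎

The claim gives $Y=\eta X+O^*(\delta_0)$. It also shows that, up to $O^*(\delta_0)$, we may compute $X$ and $R$ by weighting the vertices with $\mu$.

Replace each row vertex $v$ by an interval of length $\mu(v)$ and glue these intervals along the rows. This gives a compact 1-manifold $\Omega$. Let $U$ be the interior of the union of the intervals of regular vertices. Mapping each such interval affinely onto the intervals of its children defines an open embedding $\Phi\colon U\to\Omega$ that multiplies lengths by $\lambda$.

Let $B$ consist of $\partial\Omega$ and the endpoints of the intervals of irregular vertices and orphans. Then $|B|=O^*(\delta_0)$. A connected subset of $\Omega\setminus B$ lies either in $\Phi(U)$ or in the interval of a single orphan.

We decompose $\Omega$ into towers, as one does for interval exchanges. Each forward orbit meets $\Omega\setminus U$ at most once. Remove from $\Omega\setminus U$ all points on forward orbits of points of $B$, and let $J$ be a remaining component. The sets $J,\Phi^{-1}J,\Phi^{-2}J,\dots$ are connected and avoid $B$. This sequence continues unless it reaches the interval of an orphan. We call it the *tower* over $J$.

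The component $J$ cannot be a circle, since otherwise $\Omega$ would contain arbitrarily short circles. So there are $O^*(\delta_0)$ towers. They are disjoint, and they cover $\Omega$ up to a null set. Indeed, the set of points with infinite forward orbit is mapped into itself by the expanding injection $\Phi$, and so it is null.

If $J$ lies in the interval of an irregular vertex, then its tower has total length at most 4. Otherwise $J$ lies in the floor. As long as $\lambda^{-k}|J|>4$, the set $\Phi^{-k}J$ exists and contains the entire interval of some vertex. Lemma 4.5 applies to this vertex, so the row containing $\Phi^{-k}J$ has the move $\sigma_k$. The rest of the tower has length at most 8.

In both cases, the length of the marked part of the tower differs from $\theta$ times its total length by $O(1)$. Summing over the towers proves the proposition. ∎

### 4.4 Proof of Theorem 4.2

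Let $h_0$ be the claimed value, so that $h_0\le L^{-K}$. By Lemma 4.3 and Proposition 4.6, every $L$-patch satisfies
$$V\le(2-\eta+\theta-L^{-K}\theta)X+O^*(\delta_0),\qquad\theta X\le L^K\delta_1+O^*(\delta_0).$$
Thus $h_0V\le\delta_1+L^{-K}\cdot O^*(\delta_0)$. We fix $K$ larger than the absolute exponent implicit in this estimate. Then $h_0V\le\delta_1+\delta_0$, and so $h\ge h_0$.

For the converse we build a sector $P_k$ of a horoball. Start with one vertex of type 0 with move $\sigma_k$. Below it, construct rows with the moves $\sigma_{k-1},\dots,\sigma_0$ by replacing each vertex by its children, as described before (6). The left and right ends of each row are defects. All inner faces are cells, except for $O(k)$ open ones with fewer than $L$ corners.

Assign residues along each row and send the reports down. The insertion and deletion argument of Lemma 4.5 shows that the bracket rules can be met. Every pair of brackets is cancelled in the row of the push that matches its pop, and none reaches the floor.

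In the rest of the proof, constants may depend on $L$. Merge the tokens with adders, first combining area tokens of equal initial value into tokens of value $2q$. Only $O(1)$ tokens of less than maximal value remain. Counting cells gives $I=LY+O(k)$, so we can match the area tokens of value $L$ with the demand slots, leaving $O(k)$ defects. The result is an $L$-patch with
$$\delta_0=O(k),\qquad\delta_1=L^{-K}R+O(1).$$
Since $X$ grows exponentially in $k$, Lemma 4.3 and Proposition 4.6 give $\delta(P_k)/V(P_k)\to h_0$.

Every face that is not inner is open and has at most two corners, because of the idle slots. Attaching univalent vertices to token defects produces open faces with three corners. The remaining defects affect only $O(k)$ corners along the sides of the sector. So the sequence is tame. ∎

## 5 From many generators to two

**Proposition 5.1.** *For every finite set $S$ with $|S|\ge2$, one can compute a monomorphism $\iota\colon F(S)\to F_2$ such that:*

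1. *The map $\iota$ preserves the commutator length of all sums $w_1+\dots+w_k$ with $w_1\cdots w_k\in F(S)'$. In particular, it preserves $\operatorname{scl}(r)$ and $\|G_r\|$.*
2. *If $r$ is as in Theorem 3.4(1), then the cyclic reduction of $\iota(r)$ satisfies $C'\bigl((4q+3)/M\bigr)$.*

*Proof.* Identify $F(S)$ with the fundamental group of a connected trivalent graph $\Theta$, using a spanning tree. Label each edge by a word of length $l$ in $F_2$. We require that this defines an immersion into the rose, and that no word of length at least $l/100$ is read along two different reduced paths. For large $l$ a random immersive labelling has this property, so we can find one by search. Let $\iota$ be the induced homomorphism.

Commutator length cannot increase under $\iota$. For the converse, the cyclic words $\iota(w_j)$ are read along reduced loops in $\Theta$. They are therefore concatenations of *blocks*, one for each edge traversed. Call two letters *twins* if they traverse the same segment of $\Theta$ in opposite directions. A block is *matched* if it is paired with another block, twin by twin.

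Among the pairings of least genus, choose one with as many matched blocks as possible. No letter of an unmatched block is paired with a twin. Otherwise Lemma 2.2 would let us match two more blocks without disturbing the matched ones. Hence every unmatched block has at least 100 interior corners at vertices of degree at least 3.

Suppose that there are $b>0$ unmatched blocks, with $c$ interior corners in total. At most $2b$ vertices contain an end of an unmatched block. All other vertices incident with these blocks consist of their interior corners. So the total number of incident vertices is at most $2b+c/2-100b/6\le c/2-14b$.

The sum of the loops is null-homologous in $\Theta$, so we can instead match the unmatched blocks among themselves. This gives at least $c/2$ incident vertices and leaves all other vertices unchanged. The Euler characteristic grows by at least $14b$ and the number of components by at most $b$. So the genus drops, a contradiction.

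Thus all blocks are matched, and the surface with its disks removed maps to $\Theta$. This proves equality of commutator lengths. The statement on $\|G_r\|$ follows from Proposition 2.1(3).

For the second part, the two occurrences of a piece of length at least $l/100$ are read along the same path in $\Theta$. This path crosses at most $2q$ full edges outside the spanning tree. The tree has $2|S|-3$ edges, so the piece has length at most $2|S|(2q+1)\,l$. The whole word has length at least $Ll\ge M|S|\,l$. ∎

## 6 Proofs of the main results

Let a machine as in Setup 4.1 and an integer $k\geq6$ be given. The size of the rule in Theorem 4.2 is polylogarithmic in $M$. So we can find $M>(4q+3)k$ for which this rule satisfies Setup 3.3. Theorem 3.4 and Proposition 5.1 then produce a $C'(1/k)$ relator $r\in F_2'$ with
$$\|G_r\|=2n(q-2)-2+\frac{2n\,\theta}{qL^K(2-\eta+\theta)-(q-1)\theta}.\tag{7}$$
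If $\theta=0$, then moreover $\|G_r\|=4\cdot\operatorname{scl}(r)-2$.

*Proof of Theorem A.* We use the machine that simulates $T$ with unmarked moves. If $T$ halts, the machine goes on forever: for $j=1,2,\dots$ it counts to $j!$ and then makes one marked move.

If $T$ does not halt, then $\theta=0$ and the first statement follows.

If $T$ halts, then $E=\{e_1<e_2<\dots\}$ with $e_j\ge j!$. Hence $\limsup e_{j+1}/e_j=\infty$. Liouville's argument shows that $x=\sum_j\lambda^{-e_j}$ is transcendental. Indeed, suppose that $ax$ is an algebraic integer for some integer $a>0$. Since $\lambda$ is a unit, the numbers
$$a\Bigl(x-\sum_{i\le j}\lambda^{-e_i}\Bigr)$$
are non-zero algebraic integers in a fixed number field. They have size $O(\lambda^{-e_{j+1}})$, and all their conjugates have size $O(\lambda^{e_j})$. Their norms tend to $0$ along a subsequence, which is impossible.

So $\theta$ is transcendental. The right-hand side of (7) is a non-constant Möbius function of $\theta$ with algebraic coefficients. Hence $\|G_r\|$ is transcendental. ∎

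*Proof of Corollary B.* Stable commutator length in $F_2$ is rational [Cal09b]. So the relator of Theorem A satisfies the formula if and only if $T$ does not halt, and the non-halting machines do not form a recursively enumerable set. Likewise, each of the following is equivalent to $T$ not halting: $\|G_r\|=2n(q-2)-2$; $\|G_r\|$ is rational; $\|G_r\|$ is algebraic. ∎

*Proof of Theorem C.* For a transcendental value, apply Theorem A to a halting machine. For a quadratic irrational value, mark all moves of any machine. Then $\theta=1$, and (7) is a non-constant Möbius function of the quadratic irrational $\eta$ with rational coefficients. Finally, an extremal surface $\Sigma$ of degree $D$ would give the rational value $-2\chi(\Sigma)/D$. ∎
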